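\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{con*}{Conjecture}

\def\g{\gamma}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}

\begin{document}

\title[Zeros of $F'(s)$ and gaps between zeros of $F(s)$]
{Zeros of $F'(s)$ and prescribed gaps between zeros of $F(s)$ in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct functions $F(s)$ in the Selberg class that satisfy the Riemann
Hypothesis and whose gaps between zeros follow any prescribed sequence of
bounded discrepancy, with arbitrarily small relative error. We determine
exactly which point processes describe the zeros of functions of this kind.
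For one such $F(s)$ the zeros are simple and asymptotically equally spaced,
and yet $F'(s)$ has zeros within $o(1/\log t)$ of the critical line. Thus
Soundararajan's conjecture on zeros of the derivative is false in the Selberg
class. So is the open half of a conjecture of Radziwi{\l}{\l}.
\end{abstract}

\maketitle

\section{Introduction}

We write $s=\sigma+it$, and $p$ always denotes a prime. The letter $C$ stands
for a sufficiently large absolute constant, not necessarily the same in
different statements. Zeros are counted with multiplicity, and
$\widehat\psi(u)=\int\psi(y)e^{-iuy}\,dy$.

Two close zeros of $\zeta(s)$ produce a zero $\beta'+i\g'$ of $\zeta'(s)$ near
the critical line. K.~Soundararajan \cite{Sou} asked whether the two phenomena
are equivalent. Let $\g<\g^+$ denote consecutive ordinates of zeros of
$\zeta(s)$.

\begin{con*}[Soundararajan]
On the Riemann Hypothesis (RH), the statements
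\[
\textnormal{(A)}\ \ \liminf_{\g'\to\infty}(\beta'-1/2)\log\g'=0,
\qquad
\textnormal{(B)}\ \ \liminf_{\g\to\infty}(\g^+-\g)\log\g=0
\]
imply each other.
\end{con*}

Both statements are believed, but neither is known. For (B), gaps of
$1/2+o(1)$ times the mean spacing were obtained only recently \cite{BH,DP}.
The hope behind the conjecture is that an argument of a general nature leads
from one statement to the other. Y.~Zhang \cite{Zha} found such an argument
from (B) to (A). In the other direction, M.~Z.~Garaev and
C.~Y.~Y{\i}ld{\i}r{\i}m \cite{GYi} obtained small gaps or multiple zeros from
the stronger assumption
\begin{equation}\label{eq GY}
\liminf_{\g'\to\infty}(\beta'-1/2)(\log\g')(\log\log\g')^2=0.
\end{equation}
H.~Ki \cite{Ki} showed that (A) could also be caused by an imbalance between
the zeros on the two sides of a point. D.~W.~Farmer and Ki \cite{FKi}
illustrated this with polynomials. Their examples have nothing in the role of
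an Euler product, and they stress that more should be true for the zeta
function. Indeed the Euler product is essential to the partial converses in
\cite{FKi} and \cite{Rad}.

We show that the Euler product, the functional equation and RH together are
still not enough. Call $F(s)$ \emph{admissible of degree $d$}, where $d$ is a
positive integer, if
\begin{enumerate}
\item[(i)] $F(s)=\prod_p(1-a_pp^{-s})^{-1}$ for $\sigma>1$, with
$|a_p|\le p^{-1/3}$;
\item[(ii)] for some $Q>0$ the function $\Phi(s)=Q^s\Gamma(s/2)^dF(s)$
continues to an entire function of order one, and
$\Phi(s)=\epsilon_F\overline{\Phi(1-\bar s)}$ with $|\epsilon_F|=1$;
\item[(iii)] all zeros of $\Phi(s)$ lie on the line $\sigma=1/2$.
\end{enumerate}
Such a function belongs to the Selberg class \cite{Sel} and satisfies RH. From
now on $\rho=1/2+i\g$ is a zero of $\Phi(s)$ and $\rho'=\beta'+i\g'$ is a zero
of $F'(s)$. The positive ordinates are $\g_1\le\g_2\le\cdots$. The mean
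spacing and the normalized gaps are
\[
\lambda(t)=\frac{2\pi}{d\log t},\qquad
\delta_n=\frac{\g_{n+1}-\g_n}{\lambda(\g_n)}.
\]

Our only arithmetic input is that
\begin{equation}\label{eq quasi}
\zeta(s)\ne0\qquad(\sigma>7/8).
\end{equation}
This is proved in the recent preprint \cite{OAI}. A reader who prefers not to
rely on that work may assume RH for $\zeta(s)$, as the conjecture does.

\begin{thm}\label{thm sound}
Let $d\ge C$, and let $\eta(t)$ be a positive function with
$\eta(t)=o((\log\log t)^2)$. There is an admissible $F(s)$ of degree $d$ such
that all zeros $\rho$ are simple, $\delta_n\to1$, and
\[
\liminf_{\substack{\g'\to\infty\\ \beta'>1/2}}
(\beta'-1/2)(\log\g')\,\eta(\g')=0.
\]
\end{thm}

So (A) holds for $F(s)$ while (B) fails as badly as it can. Moreover, in the
Selberg class the factor $(\log\log\g')^2$ in \eqref{eq GY} cannot be replaced
by anything of smaller order.

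Next we consider positive proportions of zeros. Following \cite{FKi}, put
\begin{align*}
m(v)&=\liminf_{T\to\infty}\frac{\lambda(T)}{T}\,
\#\{n:\ T\le\g_n\le2T,\ \delta_n\le v\},\\
m'(v)&=\liminf_{T\to\infty}\frac{\lambda(T)}{T}\,
\#\{\rho':\ T\le\g'\le2T,\ 0\le(\beta'-1/2)\,d\log T\le v\}.
\end{align*}
For $\zeta(s)$ these functions are modelled by the zeros and critical points
of characteristic polynomials of random unitary matrices \cite{Mez,DFFHMP}.
Our second result says that every model by polynomials of fixed degree is
exact for some $F(s)$.

\begin{thm}\label{thm poly}
Let $P$ be a random polynomial of degree $q\ge2$, with any distribution, whose
zeros lie on the unit circle. For each $d\ge Cq$ there is an admissible $F(s)$
of degree $d$ with
\begin{align*}
m(v)&=\frac1q\,\E\,\#\{\text{arcs of length}\le2\pi v/q
\text{ between consecutive zeros of }P\},\\
m'(v)&=\frac1q\,\E\,\#\{w:\ P'(w)=0,\ |w|\ge e^{-v/q}\}.
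\end{align*}
Each formula holds at every $v>0$ where its right-hand side is continuous, and
the lower limit is then a limit.
\end{thm}

M.~Radziwi{\l}{\l} \cite{Rad} conjectured for $\zeta(s)$ that
$m(v/2\pi)\asymp m'(v^2)$ whenever one side is bounded below by a power of
$v$. F.~Ge \cite{Ge} proved on RH that $m(v/2\pi)\le m'(v^2)$ for small $v$.
The other half fails in the Selberg class, because $m(v)$ can be too
irregular. On the other hand, the random matrix predictions for small $v$ can
hold exactly.

\begin{cor}\label{cor rad}
There is an admissible $F(s)$ for which $m(v)\gg v^2$ but $m'(v^2)/m(v/2\pi)$
is unbounded as $v\to0$. There is another for which $m(v)\sim\pi^2v^3/9$ and
$m'(v)\sim\frac{8}{9\pi}v^{3/2}$.
\end{cor}

These results rest on a construction in which the gaps can be chosen almost
at will.

\begin{thm}\label{thm gaps}
Let $B\ge1$, $0<\varepsilon<1$, and let $x_1\le x_2\le\cdots$ be any sequence
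with $|x_n-n|\le B$. For each $d\ge CB/\varepsilon$ there is an admissible
$F(s)$ of degree $d$ such that, for all large $n$,
\[
(1-\varepsilon)(x_{n+1}-x_n)\le\delta_n\le(1+\varepsilon)(x_{n+1}-x_n).
\]
\end{thm}

Our last result determines which statistics can be had with no error at all.
A \emph{configuration} is a locally finite multiset $X\subset\R$, and
convergence of configurations means vague convergence of their counting
measures. We say that $X$ is \emph{$a$-stealthy} if
\[
\sum_{x\in X}\psi(x)=\int_\R\psi(y)\,dy,
\]
with absolute convergence, for every Schwartz function $\psi$ with
$\widehat\psi$ supported in $[-a,a]$. The name comes from statistical physics;
see \cite{GLe}. By Poisson summation, a configuration of period $q$ with $q$
points per period is $(1/q)$-stealthy. Let
$\mathcal Z(t)=\{(\g-t)/\lambda(t)\}$ be the configuration of zeros seen from
height $t$.

\begin{thm}\label{thm class}
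Let $X$ be a stationary point process on $\R$, multiple points being allowed.
The following are equivalent.
\begin{enumerate}
\item[(a)] For some admissible $F(s)$, the configuration $\mathcal Z(t)$ with
$t$ uniform in $[T,2T]$ converges in law to $X$ as $T\to\infty$.
\item[(b)] For some $a>0$, $X$ is almost surely $a$-stealthy.
\end{enumerate}
\end{thm}

For example, the periodically extended eigenangles of a Haar unitary matrix of
any fixed size occur. The sine process is a limit of these, but it does not
occur itself.

We do not settle either conjecture for $\zeta(s)$. Our functions have large
degree, and $\sum_p|a_p|^2/p$ converges, contrary to Selberg's conjecture on
this sum. What we show is that a proof for $\zeta(s)$ has to use more than RH
and Selberg's axioms.

Earlier constructions give up one of the three conditions above. Functions
with a functional equation and regularly spaced zeros on the line, but with no
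Euler product, were studied by J.~C.~Lagarias \cite{Lag}; see also
S.~M.~Gonek \cite{Gon}. Euler products with prescribed zeros, but with no
functional equation, were constructed in \cite{DMV} and \cite{Sei}, and
Lemma~\ref{lem H} is in the spirit of these papers. Point processes that share
the known statistics of the zeros of $\zeta(s)$ and have no small gaps appear
in \cite{LRo}.

The idea of our construction is as follows. Any bounded function $f(t)$ is the
argument of an Euler product on the critical line, up to an error whose
derivative is $O(\log t)$ with a constant independent of $d$. The phase of the
gamma factor has derivative about $\frac d2\log t$, so for large $d$ the error
can be absorbed by moving the zeros. This changes the required argument $f(t)$,
and a fixed point theorem makes the two choices consistent.

In Section \ref{sec prelim} we set up this construction and state the
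auxiliary results. In Section \ref{sec thms} we deduce the theorems from them.
The auxiliary results are proved in the remaining three sections.

\section{Preliminary results}\label{sec prelim}

Put $z=s-1/2$, $\ell(t)=\log(|t|+3)$ and $G(s)=Q^s\Gamma(s/2)^d$. Let
$\theta(t)$ be the continuous argument of $G(1/2+it)$ with $\theta(0)=0$. By
Stirling's formula,
\begin{equation}\label{eq theta}
\theta'(t)=\log Q+\tfrac d2\ell(t)+O(d).
\end{equation}
For admissible $F(s)$, Hadamard's factorization gives
$\Re\frac{\Phi'}{\Phi}(s)=(\sigma-1/2)\sum_\rho|s-\rho|^{-2}$. Hence, exactly
as for $\zeta(s)$ (see \cite{LMo,Sou}), if $0\le\beta'\le1$, $\g'\ge2$ and
$F(\rho')\ne0$, then
\begin{equation}\label{eq real part}
(\beta'-1/2)\sum_\rho\frac1{|\rho'-\rho|^2}=\frac d2\log\g'+O_F(1).
\end{equation}

We use \eqref{eq quasi} only through the first lemma.

\begin{lem}\label{lem Z}
The function $Z(w)=\sum_pp^{-1-w}\log p-1/w$ continues holomorphically to
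$\Re w>-1/8$. For $\Re w\ge-1/16$ and $k=0,1,2$ we have
$Z^{(k)}(w)\ll\ell(\Im w)^{2/3}$.
\end{lem}

Fix a smooth function $W:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$
on $[2,\infty)$. Put
\[
\omega(w)=\int_1^2W'(u)e^{-uw}\,du,\qquad
D(y)=\frac1\pi\int_0^\infty(1-W(u))\cos(uy)\,du,\qquad D_b(y)=bD(by).
\]
For $\Re w\ge0$, both $\omega(w)$ and $\omega'(w)$ are
$O_k(e^{-\Re w}(1+|w|)^{-k})$ for every $k$. For $b>0$ and $\Re w>0$,
\begin{equation}\label{eq laplace}
\int_0^\infty W(u/b)e^{-uw}\,du=\frac{\omega(bw)}{w}.
\end{equation}
The function $D_b$ is Schwartz, it has integral $1$, and $\widehat D_b$ is
supported in $[-2b,2b]$.

Fix $B\ge1$, and let $\mathcal B$ be the set of real $f\in L^\infty(\R)$ with
$\|f\|_\infty\le2\pi B$. Let $U(\tau)=32\log(\tau^2+\tau_0^2)$, where
$\tau_0\ge3$ is large in terms of $B$. For $f\in\mathcal B$ define
\begin{align*}
a_p(f)&=\frac{i\log p}{\pi\sqrt p}\int_\R f(\tau)\,p^{i\tau}\,
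W\Big(\frac{\log p}{U(\tau)}\Big)d\tau,\\
M_f(z)&=\frac i\pi\int_\R f(\tau)\,
\frac{\omega(U(\tau)(z-i\tau))}{z-i\tau}\,d\tau\qquad(\Re z>0),\\
L_f(t)&=\int_\R f(\tau)\,D_{U(\tau)}(t-\tau)\,d\tau .
\end{align*}
The implied constants in the next two lemmas do not depend on $B$, $\tau_0$ or
$f$.

\begin{lem}\label{lem primes}
We have $|a_p(f)|\le\frac12p^{-1/3}$ and
\[
\sum_pa_p(f)p^{-s}=M_f(z)+E_f(z)\qquad(\sigma>1),
\]
where $E_f(z)$ is holomorphic for $\Re z>-1/32$ and satisfies
$E_f(z),E_f'(z)\ll B\ell(t)^{2/3}$ there. For fixed $z$, $E_f(z)$ is the
integral of $f$ against a fixed integrable function.
\end{lem}

\begin{lem}\label{lem M}
For $z=x+it$ with $x>0$, and for $k\ge0$, we have
\[
M_f(z)\ll B\log\Big(2+\frac1{xU(t)}\Big),\qquad M_f'(z)\ll\frac Bx,\qquad
L_f^{(k)}(t)\ll_kB\,U(t)^k.
\]
The function $\Im M_f(z)$ is bounded near each point $it_0$. If $f$ is
continuous at $t_0$, it tends to $f(t_0)-L_f(t_0)$ as $z\to it_0$.
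\end{lem}

For Theorem \ref{thm sound} we need to insert one more Dirichlet series. Call
$H(s)=\sum_pc_pp^{-s}$ \emph{tame} if $|c_p|\le\frac12p^{-1/3}$, if $H'(s)$
extends holomorphically to $\sigma>1/2$ and continuously to $\sigma\ge1/2$,
and if
\[
H'(s)\ll\ell(t)^2\quad(\sigma\ge1/2),\qquad
\Re H'(1/2+it)=o(\ell(t))\quad(|t|\to\infty).
\]
For the other theorems we take $H=0$.

Given $x_1\le x_2\le\cdots$ with $|x_n-n|\le B$, put $x_n=x_1+n-1$ for
$n\le0$, and let
\[
N(y)=\max\{n:\ x_n\le y\},\qquad R(y)=N(y)-y.
\]
Then $|R(y)|\le2B$. The following is our main construction.

\begin{prop}\label{prop main}
Let $(x_n)$ be as above, let $H(s)$ be tame and let $d\ge CB$. There are an
admissible $F(s)$ of degree $d$ and a continuously differentiable function
$\varphi:\R\to\R$, with $\varphi'(t)\asymp_F\ell(t)$, such that the following
hold with $f(t)=\pi R(\varphi(t))$.
\begin{enumerate}
\item[(a)] The ordinates $\g$ are the numbers $\varphi^{-1}(x_n)$, $n\in\Z$,
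and $\varphi(\g_n)=x_n$ for $n\ge1$.
\item[(b)] $\pi\varphi'(t)=\frac d2\log t-L_f'(t)+o(\log t)$ as $t\to\infty$.
\item[(c)] For $\sigma>1/2$ we have $\log F(s)=M_f(z)+H(s)+K(z)$, where $K(z)$
is holomorphic and $K'(z)\ll B\ell(t)^{2/3}$ for $\Re z>-1/32$.
\end{enumerate}
\end{prop}

The term $L_f'$ is the source of the error $\varepsilon$ in Theorem
\ref{thm gaps}. It disappears where the sequence $(x_n)$ is stealthy. We may
always suppose that $a\le1$. The next lemma is essentially known; compare
\cite{GLe}.

\begin{lem}\label{lem stealthy}
If $X$ is $a$-stealthy, then every bounded interval $I$ contains $|I|+O(1/a)$
points of $X$. Translates and limits of $a$-stealthy configurations are
$a$-stealthy.
\end{lem}

In the next two lemmas the notation is that of Proposition \ref{prop main}.

\begin{lem}\label{lem rigid}
Let $d\ge C(B+1/a)$. Suppose that $T_j\to\infty$ and that the configurations
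$\{x_n-\varphi(T_j)\}$ converge to an $a$-stealthy configuration $X$. Then
\[
\lambda(T_j)\,\varphi'(T_j+\lambda(T_j)y)\to1
\]
locally uniformly in $y$. In particular $\mathcal Z(T_j)\to X$.
\end{lem}

\begin{lem}\label{lem local}
Let $H=0$, and put $F_T(\xi)=e^{-K(iT)}F(1/2+iT+\lambda(T)\xi)$. As
$T\to\infty$ these functions are locally bounded in $\mathbb C$, and none of
their limits is constant. If the hypotheses of Lemma \ref{lem rigid} hold with
$a=1/q$ and $X=\bigcup_{n=1}^q(y_n+q\Z)$, then, locally uniformly in
$\mathbb C$,
\begin{equation}\label{eq product}
F_{T_j}(\xi)\to\prod_{n=1}^q\big(1-e^{-2\pi(\xi-iy_n)/q}\big).
\end{equation}
\end{lem}

Finally, the imbalance described by Ki can be produced by a tame series.

\begin{lem}\label{lem H}
Suppose that $t_{j+1}\ge t_j+3$ and $\ell_j:=\log t_j\ge C8^j$ for $j\ge1$.
There is a tame $H(s)$ such that
\[
H'(s)=-\frac{i\,\ell_j\log\ell_j}{3j}+O(\ell_j)
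\qquad(\sigma\ge1/2,\ |z-it_j|\le1/\ell_j).
\]
\end{lem}

\section{Proofs of Theorems \ref{thm gaps}, \ref{thm sound}, \ref{thm class}
and \ref{thm poly}}\label{sec thms}

\begin{proof}[Proof of Theorem \ref{thm gaps}]
Apply Proposition \ref{prop main} with $H=0$. Since $U(t)\sim64\log t$, part
(b) and Lemma \ref{lem M} give $\lambda(t)\varphi'(t)=1+O(B/d)$ for large $t$,
with an absolute constant. By part (a),
$x_{n+1}-x_n=(\g_{n+1}-\g_n)\varphi'(t)$ for some $t\in[\g_n,\g_{n+1}]$. As
$\lambda(t)\sim\lambda(\g_n)$, the theorem follows.
\end{proof}

In the rest of this section implied constants may depend on $F$, except for
those in $O(1/a)$.

\begin{proof}[Proof of Theorem \ref{thm sound}]
Choose $t_j$ as in Lemma \ref{lem H}, and so large that $\log\ell_j\ge j^2$
and
\begin{equation}\label{eq eta}
\eta(t)\le j^{-3}(\log\log t)^2\qquad(t\ge t_j-1).
\end{equation}
Apply Proposition \ref{prop main} with the resulting $H(s)$, with $x_n=n$ and
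with $B=1$. By part (a) the zeros are simple. Any sequence of translates of
$\Z$ has a subsequence converging to a translate of $\Z$, which is
$1$-stealthy. So Lemma \ref{lem rigid} gives $\lambda(t)\varphi'(t)\to1$, and
therefore $\delta_n\to1$.

Let $j$ be large, let $\rho$ be a zero nearest to $1/2+it_j$, and put
\[
g(s)=\frac{F'}{F}(s)-\frac1{s-\rho},\qquad r=\frac{\lambda(t_j)}2,\qquad
A=\frac{\ell_j\log\ell_j}{3j}.
\]
Note that $A/\ell_j\to\infty$, and that the disc $|s-\rho|\le r$ lies within
$1/\ell_j$ of $1/2+it_j$. In this disc Hadamard's factorization and the
spacing of the zeros give
\[
g'(s)=-\sum_{\rho_1\ne\rho}\frac1{(s-\rho_1)^2}-\Big(\frac{G'}{G}\Big)'(s)
\ll\ell_j^2.
\]
By Proposition \ref{prop main}(c) and Lemmas \ref{lem M} and \ref{lem H}, we
have $g(\rho+r)=-iA+O(\ell_j)$. Hence $g(s)=-iA+O(\ell_j)$ throughout the
disc.

On the circle $|s-\rho|=2/A$ it follows that
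\[
(s-\rho)\frac{F'}{F}(s)=-iA(s-\rho)+1+o(1).
\]
By Rouch\'e's theorem the left-hand side has a zero $\rho'$ inside this
circle. It equals $1$ at $\rho$, so $\rho'\ne\rho$. Thus $F'(\rho')=0$,
$F(\rho')\ne0$ and $|\rho'-\rho|<2/A$. Now \eqref{eq real part} gives
\[
0<\beta'-\frac12\ll\frac{\ell_j}{A^2}\ll\frac{j^2}{\ell_j(\log\ell_j)^2}.
\]
By \eqref{eq eta}, $(\beta'-1/2)(\log\g')\,\eta(\g')\ll1/j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm class}]
Suppose that (b) holds. Let $X^{(1)},X^{(2)},\dots$ be independent copies of
$X$, and let $I_k=[k^2,(k+1)^2)$. By Lemma \ref{lem stealthy}, we can make
$X^{(k)}\cap I_k$ have exactly $2k+1$ points by deleting its first $O(1/a)$
points or by adding $O(1/a)$ points at $k^2$. These changes take place within
$O(1/a)$ of $k^2$. List all the resulting points as $x_1\le x_2\le\cdots$.
Then $x_n=n+O(1/a)$.

Let $\Psi(Y)=\exp(-\sum_{x\in Y}g(x))$, where $g\ge0$ is continuous and has
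compact support. The random variables $\int_{I_k}\Psi(X^{(k)}-y)\,dy$ are
independent, are $O(k)$, and have means $|I_k|\,\E\Psi(X)$. So by Kolmogorov's
strong law, almost surely
\[
\frac1J\int_0^J\Psi(\{x_n-y\})\,dy\to\E\Psi(X)\qquad(J\to\infty).
\]
Countably many such $\Psi$ determine convergence in law. We may therefore fix
an outcome in which every $X^{(k)}$ is $a$-stealthy and $\{x_n-y\}$, with $y$
uniform in $[0,J]$, converges in law to $X$.

Apply Proposition \ref{prop main} to this sequence, with $H=0$ and any
$d\ge C/a$. Call $t$ \emph{good} if $\varphi(t)$ is at distance at least
$\varphi(t)^{1/4}$ from every square. Since $\varphi'(t)\asymp\log t$, the
other $t\in[T,2T]$ have measure $o(T)$. The configurations
$\{x_n-\varphi(t)\}$ form a precompact family. By Lemma \ref{lem stealthy},
all their limits as $t\to\infty$ through good values are $a$-stealthy. Hence,
by Lemma \ref{lem rigid},
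\[
\lambda(t)\varphi'(t)\to1,\qquad
\Psi(\mathcal Z(t))-\Psi(\{x_n-\varphi(t)\})\to0
\]
through good values, for every bounded continuous function $\Psi$ of a
configuration. We substitute $y=\varphi(t)$ and note that
$\varphi(2T)-\varphi(T)\asymp\varphi(2T)$. This gives
\begin{equation}\label{eq average}
\frac1T\int_T^{2T}\Psi(\{x_n-\varphi(t)\})\,dt\to\E\Psi(X),
\end{equation}
and (a) follows.

Conversely, suppose that (a) holds with $F(s)=\sum_na_F(n)n^{-s}$ of degree
$d$. We may replace $\lambda(t)$ by $\lambda=\lambda(T)$ in $\mathcal Z(t)$
without changing the limit. Let $\psi$ be a real Schwartz function with
$\widehat\psi$ supported in $[-\pi/d,\pi/d]$. The explicit formula reads
\[
\sum_\g\psi\Big(\frac{\g-t}\lambda\Big)
=\frac1\pi\int_\R\psi\Big(\frac{\tau-t}\lambda\Big)\theta'(\tau)\,d\tau
-\frac\lambda\pi\,\Re\sum_{n\le\sqrt T}
\frac{\Lambda(n)a_F(n)}{n^{1/2+it}}\,\widehat\psi(\lambda\log n).
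\]
By \eqref{eq theta} the first term on the right tends to $\int\psi$. By the
mean value theorem for Dirichlet polynomials, the second has mean square
$\ll\lambda^2\sum_nn^{-5/3}\log^2n=o(1)$ on $[T,2T]$.

There are $O(\ell(u))$ ordinates in $[u,u+1]$, so the mean of
$\sum_{x\in\mathcal Z(t)}(1+x^2)^{-1}$ is bounded. By Fatou's lemma the same
holds for $X$. We may therefore truncate $\psi$ and pass to the limit, and we
find that $\sum_{x\in X}\psi(x)=\int\psi$ almost surely. Using a countable
dense set of $\psi$, we conclude that $X$ is almost surely
$(\pi/d)$-stealthy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm poly}]
Let $X$ be the configuration of real zeros $y$ of
$P(e^{i\alpha-2\pi iy/q})$, where $\alpha$ is uniform in $[0,2\pi]$ and
independent of $P$. It is stationary and $(1/q)$-stealthy. Let $F(s)$ be the
function constructed from $X$ in the preceding proof.

Let $g$ and $\chi$ be continuous functions of compact support on $\R$, with
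$\int\chi=1$. For $Y=\bigcup_{n=1}^q(y_n+q\Z)$ put
\[
\Psi(Y)=\sum_\xi g(2\pi\Re\xi)\,\chi(\Im\xi),
\]
where $\xi$ runs over the zeros of the derivative of the product in
\eqref{eq product}. This is a continuous function on the compact set of such
$Y$, and we extend it to a bounded continuous function of all configurations.
Consider
\[
S(t)=\sum_{\rho'}g\big((\beta'-1/2)\,d\log t\big)\,
\chi\Big(\frac{\g'-t}{\lambda(t)}\Big).
\]
By Lemma \ref{lem local} and Hurwitz's theorem, $F'(s)$ has a bounded number
of zeros within any fixed multiple of $\lambda(t)$ of $1/2+it$. For the same
reason $S(t)=\Psi(\{x_n-\varphi(t)\})+o(1)$ as $t\to\infty$ through good
values. Averaging over $[T,2T]$ and using \eqref{eq average}, we obtain
\[
\frac{\lambda(T)}T\sum_{T\le\g'\le2T}g\big((\beta'-1/2)\,d\log T\big)
\to\E\Psi(X)
=\frac1q\,\E\sum_{\substack{P'(w)=0\\ w\ne0}}g\Big(q\log\frac1{|w|}\Big).
\]
By \eqref{eq real part} no zero with $\beta'<1/2$ contributes for large $T$.
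Approximating the indicator function of $[-1,v]$ by $g$ gives the formula for
$m'(v)$. The formula for $m(v)$ follows in the same way from Lemma
\ref{lem rigid}. One takes $\Psi(Y)=\sum_ng(u_{n+1}-u_n)\chi(u_n)$, where
$(u_n)$ lists the points of $Y$ in order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor rad}]
Take $P(w)=w^2-2w\cos(\pi\Delta/2)+1$ with a random $\Delta\in[0,1]$. At
points of continuity in $(0,1)$, Theorem \ref{thm poly} gives
\[
m(v)=\tfrac12\,\mathbb P(\Delta\le v),\qquad
m'(v)=\tfrac12\,\mathbb P\big(2\log\sec(\pi\Delta/2)\le v\big).
\]
Here $2\log\sec(\pi\Delta/2)\sim\pi^2\Delta^2/4$ as $\Delta\to0$. For the
first assertion, let $\Delta$ take the values $\Delta_j=2^{-2^j}$, $j\ge1$,
with probabilities proportional to $\Delta_j$. Then $m(v)\gg v^2$. For
$v=\pi\Delta_j$ we have $m(v/2\pi)\ll\Delta_j^2$ and $m'(v^2)\gg\Delta_j$. For
the second assertion, let $\mathbb P(\Delta\le v)=2\pi^2v^3/9$ for small $v$.
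\end{proof}

\section{Proofs of Lemmas \ref{lem Z}, \ref{lem primes}, \ref{lem M},
\ref{lem stealthy} and \ref{lem H}}

\begin{proof}[Proof of Lemma \ref{lem Z}]
The function $Z(w)$ differs from $-\frac{\zeta'}{\zeta}(1+w)-\frac1w$ by a
Dirichlet series that converges absolutely for $\Re w>-1/2$. So
\eqref{eq quasi} gives the continuation. We apply the Borel--Carath\'eodory
and three circles theorems as in \cite[Theorem 14.2]{Tit}, with $7/8$ in place
of $1/2$. This gives
\[
\log\zeta(s)\ll_\varepsilon\ell(t)^{8\max(1-\sigma,0)+\varepsilon}
\qquad(\sigma\ge7/8+\varepsilon,\ |t|\ge1).
\]
For $\sigma\ge15/16-1/100$ and small $\varepsilon$ the exponent is less than
$2/3$. Cauchy's estimates complete the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem primes}]
The integrand in $a_p(f)$ vanishes unless $\tau^2+\tau_0^2<p^{1/32}$. Hence
$a_p(f)=0$ for $p\le\tau_0^{64}$, and
$|a_p(f)|\le4Bp^{-1/2+1/64}\log p$ for all $p$. This gives the first claim if
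$\tau_0$ is large.

Let $U\ge1$ and $\Re w>1/2$. Inverting \eqref{eq laplace}, we have
\[
\sum_p\frac{\log p}{p^{1+w}}\,W\Big(\frac{\log p}U\Big)
=\frac1{2\pi i}\int_{(1/32)}\frac{\omega(U\xi)}\xi
\Big(\frac1{w-\xi}+Z(w-\xi)\Big)d\xi .
\]
Moving the contour to the right shows that the term $1/(w-\xi)$ contributes
$\omega(Uw)/w$. Let $E(w,U)$ be the contribution of $Z(w-\xi)$. By Lemma
\ref{lem Z} it is holomorphic for $\Re w>-1/32$, and there both it and its
derivative are $O(e^{-U/32}\ell(\Im w)^{2/3})$.

Now take $w=z-i\tau$ and $U=U(\tau)$, multiply by $if(\tau)/\pi$ and
integrate. For $\sigma>1$ everything converges absolutely, and we obtain the
stated identity with
\[
E_f(z)=\frac i\pi\int_\R f(\tau)\,E(z-i\tau,U(\tau))\,d\tau .
\]
The remaining claims follow from $e^{-U(\tau)/32}=(\tau^2+\tau_0^2)^{-1}$ and
$\ell(t-\tau)\ll\ell(t)\ell(\tau)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem M}]
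Write $w=z-i\tau$ and $U=U(\tau)$. We always have $U\ge1$, and
$U\asymp U(t)$ when $|\tau-t|\le1$. The three bounds follow on integrating
\[
\frac{\omega(Uw)}w\ll\frac1{|w|(1+U|w|)},\qquad
\frac{d}{dw}\frac{\omega(Uw)}w\ll\frac1{|w|^2},\qquad
D_U^{(k)}(y)\ll_k\frac{U^{k+1}}{(1+U|y|)^{k+2}}.
\]
Next, by \eqref{eq laplace},
\[
\Re\frac{\omega(Uw)}w=\Re\frac1w-\Re\int_0^\infty(1-W(u/U))e^{-uw}\,du .
\]
The last real part is continuous for $x\ge0$ and equals $\pi D_U(t-\tau)$ when
$x=0$. It is $O(U)$, and it is $O(|t-\tau|^{-2})$ when $x\le1\le|t-\tau|$.
Hence $\Im M_f(z)$ is the Poisson integral of $f$ minus a function that is
continuous for $0\le x\le1$ and equals $L_f(t)$ when $x=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem stealthy}]
Fix a Schwartz function $\psi\ge0$ that is positive on $[-1,1]$, has integral
$1$, and has $\widehat\psi$ supported in $[-1,1]$. Then
$\sum_{x\in X}a\psi(a(x-y))=1$ for all $y$. So every interval of length $1/a$
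contains $O(1/a)$ points. Now integrate over $y\in I$. The integral of the
term $x$ is $\mathbf 1_I(x)+O((1+a\operatorname{dist}(x,\partial I))^{-2})$,
and the first claim follows. The claim about translates is clear. The uniform
bound on the number of points allows us to pass to the limit in sums of
Schwartz functions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem H}]
Put $h_j=\ell_j^{-2/3}$ and
\[
c_p=\sum_{j\ge1}\frac{i\ell_j}{j}\,p^{-1/2+it_j-1/\ell_j}\,
\frac{(1-p^{-h_j})^3}{\log p}.
\]
Then $|c_p|\le p^{-1/2}(\log p)^2\sum_j\ell_j^{-1}\le\frac12p^{-1/3}$. With
$w_j=z-it_j+1/\ell_j$, we have for $\sigma>1$
\[
H'(s)=-\sum_j\frac{i\ell_j}j\sum_p\frac{(1-p^{-h_j})^3}{p^{1+w_j}}
=-\sum_j\frac{i\ell_j}j\int_{[0,h_j]^3}
\Big(\frac2{(w_j+u)^3}+Z''(w_j+u)\Big)du_1du_2du_3,
\]
where $u=u_1+u_2+u_3$. For $\sigma\ge1/2$, Lemma \ref{lem Z} shows that $Z''$
contributes $O(\ell_j^{-1/3}\ell(t)^{2/3})$ to the $j$-th term. The integral
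of $2/(w_j+u)^3$ is
\[
J_j=\log(w_j+3h_j)-3\log(w_j+2h_j)+3\log(w_j+h_j)-\log w_j .
\]
Since $\Re w_j\ge1/\ell_j$, we have $|\Im J_j|\le4\pi$ and
$|J_j|\le2h_j^3/|w_j|^3$. Also $J_j=\log(h_j/|w_j|)+O(1)$ if $|w_j|\le h_j$.
So the series converges locally uniformly for $\sigma\ge1/2$, and
\[
H'(s)=-\frac{i\ell_j}jJ_j+O(\ell(t)^{2/3}),
\]
where the first term is present only if $|t-t_j|\le1$ for some $j$. That term
is $O(\ell_j\log\ell_j)$ and its real part is $O(\ell_j/j)$. Hence $H(s)$ is
tame. If $|z-it_j|\le1/\ell_j$, then $|w_j|\asymp1/\ell_j$, and so
$J_j=\frac13\log\ell_j+O(1)$.
\end{proof}

\section{Proof of Proposition \ref{prop main}}

For $f\in\mathcal B$ put $a_p=a_p(f)+c_p$ and
$F_f(s)=\prod_p(1-a_pp^{-s})^{-1}$. Then $|a_p|\le p^{-1/3}$. By Lemma
\ref{lem primes},
\begin{equation}\label{eq logF}
\log F_f(s)=M_f(z)+H(s)+K_f(z),\qquad
K_f(z)=E_f(z)+\sum_p\sum_{k\ge2}\frac{a_p^k}{kp^{ks}}.
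\end{equation}
The double sum converges absolutely for $\sigma\ge1/4$. Hence $K_f(z)$ and
$K_f'(z)$ are $O(B\ell(t)^{2/3})$ for $\Re z>-1/32$, and \eqref{eq logF}
continues $F_f(s)$ to a function without zeros in $\sigma>1/2$. We shall
choose $f$ so that $F_f(s)$ has a functional equation.

\emph{The fixed point.} Put
\begin{align*}
k_f(t)&=-L_f(t)+\Im\big(H(1/2+it)+K_f(it)\big),\\
\pi\varphi_f(t)&=\theta(t)+k_f(t)+\alpha_f,
\end{align*}
where the constant $\alpha_f$ is chosen so that $\varphi_f(0)=x_1-1/2$. Then
\begin{equation}\label{eq k}
k_f'(t)=-L_f'(t)+\Re\big(H'(1/2+it)+K_f'(it)\big)=-L_f'(t)+o(\ell(t))
\end{equation}
as $|t|\to\infty$, uniformly in $f$. By Lemma \ref{lem M},
$|k_f'(t)|\le C_1B\ell(t)+C_2$ for all $t$ and all $f\in\mathcal B$. Here
$C_1$ is absolute, and $C_2$ depends only on $B$ and $H$. Suppose that
$d\ge4C_1B$. By \eqref{eq theta} we can fix $Q$ so large that
\[
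\pi\varphi_f'(t)\ge\tfrac d4\ell(t)\qquad(t\in\R,\ f\in\mathcal B).
\]
Thus every $\varphi_f$ is an increasing bijection of $\R$, and
$\varphi_f'(t)\asymp\ell(t)$.

Give $\mathcal B$ the weak-$*$ topology of $L^\infty(\R)$. It is then convex,
compact and metrizable. Since $|R|\le2B$, the map
$f\mapsto\pi R\circ\varphi_f$ sends $\mathcal B$ into itself. We check that it
is continuous. Each of $a_p(f)$, $E_f(it)$ and $L_f(t)$ is the integral of $f$
against an integrable function. So if $f_j\to f$, then
$\varphi_{f_j}(t)\to\varphi_f(t)$ for every $t$; for the double sum in
\eqref{eq logF} we use dominated convergence. The function $R$ is continuous
except at the points $x_n$. Hence $R(\varphi_{f_j}(t))\to R(\varphi_f(t))$ for
all but countably many $t$. Bounded convergence almost everywhere implies
weak-$*$ convergence, so the map is continuous.

By the Schauder--Tychonoff theorem there is an $f\in\mathcal B$ with
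$f=\pi R\circ\varphi_f$. Fix it, and write $F$, $K$ and $\varphi$ for $F_f$,
$K_f$ and $\varphi_f$. Parts (b) and (c) follow from \eqref{eq theta},
\eqref{eq k} and \eqref{eq logF}.

\emph{The functional equation and the zeros.} For $\sigma>1/2$ let
\[
g(s)=i\alpha_f+\log G(s)+\log F(s).
\]
By Lemma \ref{lem M}, $\Im g(s)$ is bounded near each point $1/2+it$. If
$\varphi(t)$ is not one of the $x_n$, then its limit at that point is
\begin{equation}\label{eq boundary}
\alpha_f+\theta(t)+k_f(t)+f(t)=\pi\varphi(t)+\pi R(\varphi(t))
=\pi N(\varphi(t)).
\end{equation}

Let $s_0=1/2+it_0$, and let $\nu\ge0$ be the number of $n$ with
$x_n=\varphi(t_0)$. The right-hand side of \eqref{eq boundary} is a step
function that jumps by $\pi\nu$ at $t_0$. The boundary values of
$\nu\arg(s-s_0)$ have the same jump. So the imaginary part of
$g(s)-\nu\log(s-s_0)$ is bounded in a small half-disc about $s_0$, and it has
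a constant boundary value on the diameter with $s_0$ removed. By Schwarz
reflection it extends to a bounded harmonic function on the punctured disc,
and hence to the whole disc. Therefore $g(s)-\nu\log(s-s_0)$ extends
holomorphically to the disc.

It follows that $\Xi(s)=e^{g(s)}$ continues across the critical line and
vanishes to order exactly $\nu$ at $s_0$. By \eqref{eq boundary} it is real on
the line. So the formula $\Xi(s)=\overline{\Xi(1-\bar s)}$ extends it to an
entire function, whose zeros are exactly the points
$1/2+i\varphi^{-1}(x_n)$. Since $x_0<\varphi(0)<x_1$, the zeros with positive
ordinate are those with $n\ge1$. As $\Phi=e^{-i\alpha_f}\Xi$, we have proved
(a), RH and the functional equation.

\emph{The order.} For $\sigma\ge1/2$ we have $H(s)\ll\ell(t)^2$, by
integration from $\sigma=2$. So \eqref{eq logF}, Lemma \ref{lem M} and the
functional equation give
\[
\log^+|\Xi(s)|\ll_F(|s|+2)\log(|s|+2)+\log\Big(2+\frac1{|\sigma-1/2|}\Big)
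\qquad(\sigma\ne1/2).
\]
The left-hand side is subharmonic, and averaging over discs of radius $1$
removes the last term. Hence $\Xi(s)$ has order at most one. Its zeros show
that the order equals one. Thus $F(s)$ is admissible. \qed

\section{Proofs of Lemmas \ref{lem rigid} and \ref{lem local}}

In both proofs we may pass to subsequences, since it is enough to show that
every subsequence has a further subsequence with the stated limit. Write
$\lambda_j=\lambda(T_j)$ and
\[
b=\lim_{T\to\infty}\lambda(T)U(T)=128\pi/d.
\]
Since $d\ge C(B+1/a)$, both $bB$ and $b/a$ are as small as we please.

\begin{proof}[Proof of Lemma \ref{lem rigid}]
Put $\kappa_j(y)=L_f(T_j+\lambda_jy)/\pi$. By Lemma \ref{lem M} we may assume
that $\kappa_j\to\kappa$ locally uniformly together with all derivatives.
Here $|\kappa|\ll B$ and $|\kappa'|\ll bB$, so that $|\kappa'|\le1/2$. By
Proposition \ref{prop main}(b),
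\begin{equation}\label{eq phi limit}
\lambda_j\varphi'(T_j+\lambda_jy)\to1-\kappa'(y).
\end{equation}
We must show that $\kappa$ is constant.

We may also assume that $R(\varphi(T_j)+y)\to R^*(y)$ locally uniformly on
$\R\setminus X$. Then $|R^*|\le2B$, and the distributional derivative of $R^*$
is the counting measure of $X$ minus Lebesgue measure. The Fourier transform
of this derivative vanishes on $(-a,a)$. Since $R^*$ is bounded, it follows
that $R^*=r+R_0$, where $r=D_b*R^*$ is a constant of size $O(B)$ and
$\widehat R_0$ vanishes on $(-a,a)$. Thus $D_b*R_0=0$. Moreover $R_0$ has a
primitive that is $O(B/a)$. This is Bohr's inequality; to see it, convolve
$R_0$ with a function of $L^1$ norm $O(1/a)$ whose Fourier transform is
$1/(iu)$ for $|u|\ge a/2$.

In the integral defining $L_f(T_j+\lambda_jy)$, the range $|\tau-T_j|>1$
contributes
\begin{equation}\label{eq tail}
\ll B\int_{|\tau-T_j|>1}\frac{d\tau}{U(\tau)(\tau-T_j)^2}=o(1).
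\end{equation}
In the remaining range $\lambda_jU(\tau)\to b$ uniformly. By
\eqref{eq phi limit},
$f(T_j+\lambda_jy)\to\pi R^*(y-\kappa(y)+\kappa(0))$ for almost every $y$. Put
$\kappa_0=\kappa-r$ and $V(y)=R_0(y+\kappa(0)-r)$. Dominated convergence gives
\begin{equation}\label{eq kappa}
\kappa_0(y_0)=\int_\R D_b(y_0-y)\,V(y-\kappa_0(y))\,dy\qquad(y_0\in\R).
\end{equation}

Let $A=\sup|\kappa_0|$, so that $A\ll B$. By \eqref{eq kappa},
$\widehat\kappa_0$ is supported in $[-2b,2b]$. Bernstein's inequality gives
$|\kappa_0^{(k)}|\le(2b)^kA$. Hence, for $0\le\mu\le1$, the function
$Y(y)=y-\mu\kappa_0(y)$ satisfies
\[
\tfrac12\le Y'\le\tfrac32,\qquad Y''\ll b,\qquad Y'''\ll b^2.
\]
Fix $y_0$, and put $\psi(y)=D_b(y_0-y)$ and $I(\mu)=\int\psi(y)V(Y(y))\,dy$.
Then $I(0)=0$ and $I(1)=\kappa_0(y_0)$.

Let $V_1\ll B/a$ be a primitive of $V$, and let $\mathcal D$ be the operator
$h\mapsto(h/Y')'$. Suppose for a moment that $V$ is smooth with bounded
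derivative. Integrating by parts twice, we find that
\[
I'(\mu)=-\int_\R\psi\,\kappa_0\,V'(Y)\,dy
=-\int_\R\mathcal D^2(\psi\kappa_0)\,V_1(Y)\,dy\ll\frac{b^2AB}a,
\]
because $\|\psi^{(k)}\|_1\ll_kb^k$. The resulting bound for $I(1)-I(0)$
involves $V$ only through $\sup|V_1|$. So it holds for our $V$ as well, by
mollification. Taking the supremum over $y_0$, we get $A\ll(bB)(b/a)A$, with
an absolute constant. Therefore $A=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem local}]
Let $\xi$ lie in a fixed bounded set, on which the implied constants may
depend, as they may on $F$. For $\Re\xi>0$, Proposition \ref{prop main}(c) and
Lemma \ref{lem M} give
\begin{equation}\label{eq FT}
\log F_T(\xi)=M_f(iT+\lambda(T)\xi)+o(1)\ll\log(2+1/\Re\xi).
\end{equation}
By the functional equation and Stirling's formula,
$|F_T(-\bar\xi)|\asymp|F_T(\xi)|$. Since $\log^+|F_T|$ is subharmonic, it
follows that the family is locally bounded. By \eqref{eq FT} we have
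$|F_T(1)|\gg1$, while $F_T$ has a zero at bounded distance from the origin. So
no limit is constant.

Now let $X$ be periodic as in the statement, and let $R^*$ be as in the
preceding proof. By Lemma \ref{lem rigid}, $f(T_j+\lambda_jy)\to\pi R^*(y)$
almost everywhere. The bound \eqref{eq tail} applies also to the integral
defining $M_f$. Hence, for $\Re\xi>0$,
\begin{equation}\label{eq M limit}
M_f(iT_j+\lambda_j\xi)\to
i\int_\R R^*(y)\,\frac{\omega(b(\xi-iy))}{\xi-iy}\,dy .
\end{equation}
The function $R^*$ has the boundedly convergent Fourier series
\[
R^*(y)=r+\sum_{n=1}^q\sum_{k\ne0}\frac{e^{2\pi ik(y-y_n)/q}}{2\pi ik}.
\]
By \eqref{eq laplace} and Fourier inversion,
\[
\int_\R e^{-iuy}\,\frac{\omega(b(\xi-iy))}{\xi-iy}\,dy=2\pi W(u/b)e^{-u\xi}.
\]
Here $W(u/b)=0$ for $u\le0$ and $W(u/b)=1$ for $u\ge2\pi/q$. So the limit in
\eqref{eq M limit} is
\[
-\sum_{n=1}^q\sum_{k\ge1}\frac{e^{-2\pi k(\xi-iy_n)/q}}k
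=\sum_{n=1}^q\log\big(1-e^{-2\pi(\xi-iy_n)/q}\big).
\]
This proves \eqref{eq product} for $\Re\xi>0$, and Vitali's theorem extends it
to $\mathbb C$.
\end{proof}

\end{document}
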